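# Revivals and the Gap of Pure Gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use higher-genus consistency to bound the dimension $\Delta_0$ of the lightest Virasoro primary in a 2D CFT at large central charge. Modular invariance of the torus gives $\Delta_0\lesssim\mu_0c$ with $\mu_0=1/9.1266\ldots$, already below the bound $c/8.503$ of Hartman, Mazáč and Rastelli. A theory can come close to $\mu_0c$ only if its spectral form factor revives after one light-crossing time. We prove that genus-two reflection positivity forbids this revival when all nontrivial primaries have $h,\bar h\ge\epsilon c$. Such theories obey the strictly stronger bound $\Delta_0\lesssim(\mu_0-e^{-C/\epsilon})c$, with $C$ an absolute constant. In particular this holds for pure gravity in AdS$_3$.

## 1 Introduction

How heavy can the lightest excitation of a theory of quantum gravity be? In AdS$_3$ this is a sharp question about 2D CFTs. Gravitons make up the Virasoro module of the identity, so the question concerns the dimension $\Delta_0$ of the first nontrivial primary as $c\to\infty$. The extreme case is pure gravity, where every nontrivial primary is a black hole, with $h,\bar h\ge(c-1)/24$.

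The known upper bounds on $\Delta_0$ come from the torus partition function. Hartman, Mazáč and Rastelli [1] related this problem to the Cohn–Elkies bound on sphere packing and proved $\Delta_0\lesssim c/8.503$. They also pointed out that a CFT obeys many further consistency conditions, and left open what those imply. In this paper we show that they lower the coefficient of $c$ for theories with a twist gap.

Define

$$x_0=\frac2\pi\log(1+\sqrt2),\qquad \mu_0=\frac{1+x_0^2}{12}=\frac1{9.1266\ldots}. \tag{1.1}$$

**Theorem.** *Every sequence of compact unitary CFTs with $c\to\infty$ satisfies*

$$\limsup\Delta_0/c\le\mu_0 . \tag{1.2}$$

*There is an absolute constant $C$ with the following property. If all nontrivial primaries have $h,\bar h\ge\epsilon c$ for a fixed $\epsilon\in(0,1]$, then*

$$\limsup\Delta_0/c\le\mu_0-e^{-C/\epsilon}. \tag{1.3}$$

Our main result is (1.3). Pure gravity is covered by $\epsilon=1/25$. Read in the other direction, (1.3) constrains every CFT: a sequence with $\Delta_0/c\to\mu_0$ must contain almost conserved currents, of twist $o(c)$.

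The torus bound (1.2) is a Virasoro counterpart of the recently determined asymptotics of the Cohn–Elkies bound [2]. We derive it in full because (1.3) rests on understanding when it is nearly saturated. We do not compute $C$, and the gain in (1.3) should be expected to be numerically tiny. Without a twist gap we obtain nothing beyond (1.2).

Section 2 reviews earlier bounds and fixes conventions, and Section 3 outlines the argument. Section 4 proves that thermal two-point functions decay. Section 5 transfers this decay to the partition function through a genus-two surface. Section 6 derives the bounds, and Section 7 discusses open questions. An appendix bounds the size of correlators.

## 2 Review of Modular Bootstrap

### 2.1 Overview of existing bounds

Hellerman [3] proved $\Delta_0\lesssim c/6$. Numerical work [4, 5] improved this and suggested an asymptotic slope of $1/9.08$ for the spinless bootstrap. The best analytic bound in the literature is $c/8.503$ [1].

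In the opposite direction, Chang, Liu and Ma [6] construct torus partition functions with $h,\bar h\ge(c-1)/24$ and $\Delta_0/c$ bounded away from $1/12$ from above. Thus even for pure gravity the torus cannot give the slope $1/12$. Perlmutter [7] reaches that slope, up to one exceptional value of the scalar gap, under an assumption on spectral statistics. We make no such assumption. Genus-two crossing was developed in [8].

For the chiral algebra $U(1)^c$ the spinless bound is asymptotic to $c/\pi^2$, as conjectured in [9] and proved in [2]. Zubrilina [10] then showed that sphere packings are exponentially less dense than the Cohn–Elkies bound allows. She did so by proving cancellation in the theta function along a curve that approaches $\tau=1$. Our overall strategy follows hers. Her proof of cancellation uses Euclidean geometry, which has no counterpart in a general CFT. Sections 4 and 5 supply a different mechanism.

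### 2.2 Partition functions

By a CFT we mean a compact unitary theory with $c=\bar c$, integer spins and a unique vacuum. Its amplitudes on Riemann surfaces obey sewing and reflection positivity, with the usual Weyl anomaly [11]. We only use genus at most three. Changing the metric multiplies an amplitude by $e^{ca}$, where $a$ does not depend on the theory.

The spinless partition function and the vacuum character are

$$Z(\tau)=\mathrm{Tr}\,q^{L_0+\bar L_0-c/12}=Z(-1/\tau),\qquad \chi(\tau)=q^{-c/12}\prod_{n\ge2}(1-q^n)^{-2},$$

with $q=e^{2\pi i\tau}$. We assume throughout that $c$ is large and $\Delta_0>c/11$, since otherwise there is nothing to prove. The light spectrum is then sparse, and the result of Hartman, Keller and Stoica [12] gives

$$\sum_{\rm states}e^{-2\pi\Delta}=e^{o(c)}. \tag{2.1}$$

The letters $K$ and $\kappa$ denote positive absolute constants, which may change from line to line. We abbreviate

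$$\mathcal K=\exp K\Big(c+\sum_i\Delta_i\Big),$$

where the sum is over the states involved. Appendix A proves the following estimate.

**Lemma.** *Insert four unit vectors on the sphere at points of cross-ratio $1/2$, using local coordinates from a fixed compact family. Their correlator is at most $\mathcal K$ in absolute value.*

Taking one vector to be the vacuum gives the same bound for three-point functions.

We use an orthonormal basis of states proportional to $L_{-1}^m\bar L_{-1}^{\bar m}\phi$. Here $\phi$ is a quasi-primary, Hermitian up to a phase. We take it to be a product of a left and a right descendant of a Hermitian Virasoro primary.

## 3 The relation between gaps and revivals

The function $Z(1+iy)$ is the amplitude for a thermal state to return to itself after light has travelled once around the circle. It is bounded by $Z(iy)\approx e^{\pi c/6y}$. We will see in Section 6 that a gap close to $\mu_0c$ requires this bound to be nearly attained at small $y$. With a twist gap, that is impossible.

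**Proposition.** *For every $\gamma>0$ there is a constant $C_\gamma$ such that, if all nontrivial primaries have $h,\bar h\ge\epsilon c$ and $c\ge c(\gamma,\epsilon)$, then*

$$|Z(1+iy)|\le e^{-\gamma c}\,e^{\pi c/6y}\qquad\text{for }0<y\le\epsilon/C_\gamma . \tag{3.1}$$

The proof combines two familiar ideas. In a finite system, the two-point function averaged over all operators equals the spectral form factor [13]. In a CFT, revivals are associated with an abundance of conserved currents [14]. We turn the first statement into an inequality at genus two, and the second into an estimate that is uniform in $c$. The twist gap is assumed in Sections 4 and 5.

## 4 Thermal Correlators with a Twist Gap

### 4.1 Four-point functions

Let $\phi,\psi$ be quasi-primaries in our basis, with $\phi$ outside the vacuum module. On the cylinder $w\sim w+2\pi i$, consider

$$f(u,\bar u)=\langle\psi|\,\phi(u+i\pi,\bar u-i\pi)\,\phi(0)\,|\psi\rangle,\qquad |{\rm Im}\,u|,\ |{\rm Im}\,\bar u|\le\pi/2,$$

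with $u$ and $\bar u$ independent. Define the radial coordinate [15] by $e^{-u}=4\rho/(1-\rho)^2$, and likewise $\bar\rho$. Explicitly, $\rho=(v-1)/(v+1)$ with $v=\sqrt{1+e^{-u}}$. Since $|v|\ge1$ and $|\arg v|\le\pi/4$,

$$|1+\rho|\asymp1,\quad 1-|\rho|\asymp|1-\rho|,\quad |\rho|\le Ke^{-{\rm Re}\,u},\quad |\rho(1-\rho)^2|\asymp e^{-|{\rm Re}\,u|}. \tag{4.1}$$

Set $\nu=h_\phi+h_\psi$, $\bar\nu=\bar h_\phi+\bar h_\psi$, and

$$B_\pm=(1-\rho)^{2\nu}(1-\bar\rho)^{2\bar\nu}\sum_n(\pm1)^{h_n-\bar h_n}\,\big|\langle n|\phi(1)\psi(-1)|0\rangle\big|^2\rho^{h_n}\bar\rho^{\bar h_n}.$$

A Möbius transformation gives $|f|=|J\bar JB_-|$, where

$$J=4^{h_\phi}\,[\rho(1-\rho)^2]^{-h_\psi}(1+\rho)^{2h_\psi-2h_\phi}$$

and $\bar J$ is its right-moving analogue. By (4.1),

$$|f|=e^{O(\Delta_\phi+\Delta_\psi)}\,e^{h_\psi|{\rm Re}\,u|+\bar h_\psi|{\rm Re}\,\bar u|}\,|B_-|. \tag{4.2}$$

Exchanging the two $\phi$'s leaves $|f|$ unchanged, so

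$$|B_-(u,\bar u)|\le\mathcal K\,|B_-(-u,-\bar u)|. \tag{4.3}$$

**A uniform bound.** Take $\rho,\bar\rho\in(0,1)$, and define $\rho'$ by $4\rho'/(1+\rho')^2=1-4\rho/(1+\rho)^2$. In the crossed channel,

$$B_+=4^{\nu+\bar\nu}\rho^\nu\bar\rho^{\bar\nu}\,\Big|\sum_n\langle0|\psi(1)\psi(-1)|n\rangle\langle n|\phi(1)\phi(-1)|0\rangle\,\rho'^{\,h_n}\bar\rho'^{\,\bar h_n}\Big| .$$

If $\rho,\bar\rho\ge\rho_0=3-2\sqrt2$, then $\rho',\bar\rho'\le\rho_0$. Cauchy–Schwarz bounds the sum in terms of $\langle\phi\phi\phi\phi\rangle$ and $\langle\psi\psi\psi\psi\rangle$ at cross-ratio $1/2$, so the Lemma gives $B_+\le\mathcal K$. The series defining $B_+$ increases in both variables. Hence $B_+\le\mathcal K$ on all of $(0,1)^2$.

Comparing the series term by term and using (4.1), we get $|B_-|\le\mathcal K$ for complex $u,\bar u$ as well. Write $B_-=B_{\rm vac}+B_H$, where $B_{\rm vac}$ comes from states $n$ in the vacuum module. All other states have $h_n,\bar h_n\ge\epsilon c$, so the same comparison gives

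$$|B_H|\le\mathcal K\min\big(1,\ e^{-\epsilon c\,{\rm Re}\,u},\ e^{-\epsilon c\,{\rm Re}\,\bar u}\big). \tag{4.4}$$

**The vacuum module.** The term $B_{\rm vac}$ vanishes unless $\phi$ and $\psi$ descend from the same primary, of weights $h,\bar h>0$. In that case it factorizes as $F(u)\bar F(\bar u)$, where each factor depends only on the corresponding chiral parts of $\phi$ and $\psi$.

We need one known property of Virasoro blocks [16]. Let $c=1+6Q^2>1$, and let $\mathcal F(z)=1+\dots$ be the vacuum block of four identical primaries of weight $h=\alpha(Q-\alpha)>0$. As $z\to1^-$, the product $(1-z)^{2h}\mathcal F(z)$ behaves as $(1-z)^{h_*}$ up to logarithms. Here $h_*=2\alpha(Q-2\alpha)$ for real $\alpha<Q/4$, and $h_*=(c-1)/24$ otherwise. In both cases $h_*>0$. No uniformity in $c$ is required.

When the left parts of $\phi$ and $\psi$ are the primary itself, $F$ equals

$$F_0(u)=2^{-4h}(1-\rho)^{4h}\mathcal F\big(4\rho/(1+\rho)^2\big).$$

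Thus $F_0(+\infty)=2^{-4h}$ and $F_0(-\infty)=0$.

First replace the right parts of $\phi,\psi$ by the primary and send $\bar u\to+\infty$. Then $B_-\to2^{-4\bar h}F(u)$, which shows $|F(u)|\le\mathcal K$.

Next replace the left parts by the primary and send $u\to+\infty$ in (4.3). The left side tends to $2^{-4h}|\bar F(\bar u)|$. On the right, the vacuum term tends to zero because $F_0(-\infty)=0$, and the rest obeys (4.4). Therefore $|\bar F(\bar u)|\le\mathcal K e^{\epsilon c\,{\rm Re}\,\bar u}$.

Combining these estimates, for $t\ge0$,

$$|B_-(u,\bar u)|\le\mathcal Ke^{-\epsilon ct}\qquad\text{if }{\rm Re}\,u\ge t-1,\quad {\rm Re}\,\bar u\le1-t. \tag{4.5}$$

**Descendants.** Let $O,P$ be arbitrary basis states, with $O$ outside the vacuum module. We insert $O$ using the local coordinate $\xi=\tanh(w/2)$, which is a Möbius function of $e^w$. Let $O^\dagger(t)$ be its adjoint, inserted at $w=t+i\pi$, $\bar w=-t-i\pi$. We claim that

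$$|\langle P|O^\dagger(t)\,O|P\rangle|\le\mathcal K\,e^{(\Delta_P-\epsilon c)\,{\rm Re}\,t},\qquad {\rm Re}\,t\ge0,\quad|{\rm Im}\,t|\le\pi/4. \tag{4.6}$$

For quasi-primaries this follows from (4.2) and (4.5). For descendants we apply Cauchy's formula in each chiral position. On a circle of radius $\delta$, a normalized $m$-th derivative costs $\delta^{-m}\sqrt{m!/(2h)_m}\le\delta^{-m}$, since every nonzero weight is at least 1.

For $O$ and $O^\dagger$ take $\delta$ small and fixed. For $P$, go to the plane, where the other two operators sit at radii $e^{\pm{\rm Re}\,t/2}$. Use circles of radius $\delta e^{-{\rm Re}\,t/2}$ about $0$ and, in the inverted coordinate, about $\infty$. These displacements change $u,\bar u$ by $O(\delta)$ and produce Jacobians bounded by $\mathcal K$. Each level of $P$ costs $\delta^{-2}e^{{\rm Re}\,t}$ in total, which proves (4.6).

### 4.2 Decay of the two-point function

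Now also identify $w\sim w+L$. Let $H$ be the Hamiltonian on the circle of length $L$, and define

$$G_O(t)=\mathrm{Tr}\big(e^{-(\pi+it)H}\,O\,e^{-(\pi-it)H}\,O^\dagger\big).$$

This is analytic for $|{\rm Im}\,t|<\pi$. Its spectral sum has positive coefficients, so $|G_O(t)|\le G_O(i\,{\rm Im}\,t)$. For imaginary $t$, quantizing in the other direction gives

$$G_O(t)=e^{cL/12}\sum_Pe^{-L\Delta_P}\langle P|O^\dagger(t)\,O|P\rangle .$$

By (4.6) and (2.1), there is an absolute constant $\Lambda$ such that this series converges uniformly for $0\le{\rm Re}\,t\le L-\Lambda$ and $|{\rm Im}\,t|\le\pi/4$. It therefore represents $G_O$ there, and

$$\log|G_O(t)|\le cL/12+K(c+\Delta_O)-\epsilon c\,{\rm Re}\,t .$$

Without its last term, this bound extends to the whole strip, because $|G_O(t)|\le G_O(i\,{\rm Im}\,t)$.

On the half-strip ${\rm Re}\,t\ge L-\Lambda$, apply the maximum principle with the harmonic function $e^{-2({\rm Re}\,t-L+\Lambda)}\cos(2\,{\rm Im}\,t)$. This function vanishes on the sides and is at most 1 on the end. At $t=L$ we obtain, for $L\ge2\Lambda$,

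$$|G_O(L)|\le\exp\big[cL/12+K(c+\Delta_O)-\kappa\epsilon cL\big]. \tag{4.7}$$

## 5 From Genus Two to Genus One

### 5.1 Averaging over operators

Fix a small $\beta>0$, put $r=e^{-\beta/2}$, and take $L$ large. From the torus of Section 4.2 remove the discs $|\xi|<r$ and $|\xi|>1/r$, which surround $w=0$ and $w=i\pi$. Glue their boundaries by $\xi\sim r^2\xi$. This produces a genus-two surface $\Sigma$ with amplitude

$$\mathcal G_1=\sum_Or^{2\Delta_O}G_O(0).$$

Evolution by time $L$ equals, up to a phase, the operator

$$R=e^{2\pi i(L_0+\bar L_0)} .$$

It commutes with every Virasoro generator, so it can be inserted along a circle without reference to a metric or a parametrization. Inserting $R$ and $R^{-1}$ on the circles ${\rm Im}\,w=\pm\pi/2$ gives

$$\mathcal G_R=\sum_Or^{2\Delta_O}G_O(L). \tag{5.1}$$

We now bound $\mathcal G_R$ from both sides.

### 5.2 A lower bound from reflection positivity

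The reflection $w\to\bar w$ fixes a single circle on $\Sigma$, formed by the lines ${\rm Im}\,w=0,\pi$ joined through the new handle. This circle divides $\Sigma$ into a one-holed torus $Y$ and its mirror image $\bar Y$. Let $\Psi_1$ and $\Psi_R$ be the states prepared by $Y$ without and with the insertion of $R$. With a common normalization,

$$\mathcal G_1=\|\Psi_1\|^2,\qquad\mathcal G_R=\|\Psi_R\|^2 .$$

The segment ${\rm Re}\,w=0$ closes up to a non-separating loop in $Y$. Cut along it and cap both sides with the vacuum. The result is a disc $Y_0$, which prepares a state $\Phi$.

The surface $Y_0\cup\bar Y_0$ is a sphere, and $Y\cup\bar Y_0$ is a torus. This torus is rectangular, because the reflection $\xi\to1/\bar\xi$ has two fixed circles on it, one of which carries $R$. Write its modulus as $iy=2\pi i/L'$. The torus consists of fixed pieces joined by a tube of length $L-O_\beta(1)$. Hence $L'=L+O_\beta(1)$, and $L'$ is continuous in $L$.

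Cauchy–Schwarz and Weyl covariance give

$$\mathcal G_R\ge\frac{|\langle\Phi,\Psi_R\rangle|^2}{\|\Phi\|^2}=|Z(1+iy)|^2e^{ca},\qquad \frac{|\langle\Phi,\Psi_1\rangle|^2}{\|\Phi\|^2}=Z(iy)^2e^{ca}, \tag{5.2}$$

with $a=a(\beta,L)$ independent of the theory.

We may therefore find $a$ from the second formula, applied to a fixed $c=1$ compact boson. Choose a metric that equals $|d\log\xi|^2$ away from small neighbourhoods of $\xi=\pm1$, where the long tube is attached. As $L\to\infty$ only the vacuum propagates through that tube. The amplitudes of $Y\cup\bar Y$, $Y\cup\bar Y_0$ and $Y_0\cup\bar Y_0$ then reduce to a common factor times the amplitude of a flat surface.

For $Y\cup\bar Y$ that surface is a torus of circumference $\beta$ and length $2\pi$. For the other two it is the same torus with the vacuum projected in once or twice, and both have amplitude $e^{\pi^2/3\beta}$. The common factor is $e^{(L-\beta)/12}$, since $e^{-L/12}\mathcal G_1\to\mathrm{Tr}\,r^{2(L_0+\bar L_0)}$. Finally, $Z(iy)e^{-L'/12}\to1$ for the boson. Hence

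$$a=\frac L{12}-\frac{L'}6+\frac{\pi^2}{3\beta}-\frac\beta{12}+o(1)\qquad(L\to\infty).$$

Returning to the general theory, for $\beta\le1$ and $L\ge L(\beta)$ we have

$$e^{-cL/12}\,\mathcal G_R\ge|Z(1+iy)|^2\,e^{-\pi c/3y}\,\exp c\Big(\frac{\pi^2}{3\beta}-1\Big). \tag{5.3}$$

### 5.3 An upper bound

Equation (4.7) does not cover operators in the vacuum module, which do revive. To control them, define a positive operator $M$ by

$$\langle O'|M|O\rangle=e^{-cL/12}\,r^{\Delta_O+\Delta_{O'}}\,\mathrm{Tr}\big(e^{-\pi H}Oe^{-\pi H}O'^\dagger\big).$$

We claim that for $\beta$ sufficiently small and $L\ge L(\beta)$,

$$\mathrm{Tr}\,M^k\le\exp c\Big(\frac{\pi^2}{3k\beta}+K\Big),\qquad k=1,2, \tag{5.4}$$

with $K$ independent of $\beta$.

To see this, expand each factor of $M$ in the states $P$ that run along its long tube, with weights $e^{-L\Delta_P}$. Up to a factor $e^{-k\beta c/12}$, each term is a $2k$-point function on the flat torus with coordinate $\log\xi$ and periods $k\beta$, $2\pi i$. Quantize this torus on the circle of length $k\beta$. It becomes two tubes of length $\pi$, joined at two spheres that each carry $k$ equally spaced insertions.

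A state of dimension $\Delta$ in either tube has weight $\exp[-2\pi^2(\Delta-c/12)/k\beta]$. Each sphere is a three-point function, or a four-point function at the points $0,\infty,\pm1$, which have cross-ratio $1/2$ in a suitable order.

The local coordinate $z$ of an insertion $P$ is related to the plane coordinate on the sphere by $\pm\exp(\pm4\pi i\,{\rm artanh}\,z/k\beta)$. After the rescaling $z\to\beta z$, these maps lie in a fixed compact family. The Lemma therefore bounds each sphere by $\mathcal K\prod\beta^{-\Delta_P}$. By (2.1), the sums over states in the two tubes converge for small $\beta$, and the sums over $P$ converge for $L\ge2\log(1/\beta)+K$. This proves (5.4).

Now split (5.1) into three parts, using a cutoff $\Delta_O=\lambda c$.

1. **States above the cutoff.** Use $|G_O(L)|\le G_O(0)$ and (5.4) with $k=1$ and $\beta$ replaced by $\beta/2$. Their contribution to $e^{-cL/12}\mathcal G_R$ is at most $\exp c(-\beta\lambda/2+2\pi^2/3\beta+K)$. Choose $\lambda=\lambda(\beta)$ so that this is at most 1.

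2. **States below the cutoff, outside the vacuum module.** By (4.7) and (2.1) they contribute at most $\exp[K(1+\lambda)c-\kappa\epsilon cL]$. This is at most 1 once $L\ge C(\beta)/\epsilon$.

3. **States below the cutoff, in the vacuum module.** There are only $n=e^{O(\sqrt{\lambda c})}$ of these. By Cauchy–Schwarz they contribute at most $\sqrt{n\,\mathrm{Tr}M^2}\le\exp c(\pi^2/12\beta+K)$ for large $c$.

Comparing the total with (5.3) gives

$$|Z(1+iy)|\,e^{-\pi c/6y}\le\exp\Big[-c\Big(\frac{\pi^2}{8\beta}-K\Big)\Big].$$

Given $\gamma$, choose $\beta$ so that $\pi^2/8\beta-K\ge\gamma$. As $L$ increases from $C(\beta)/\epsilon$, the parameter $y=2\pi/L'$ takes every value below $\epsilon/C_\gamma$, for a suitable $C_\gamma$. This proves the Proposition.

## 6 Bounds at Large Central Charge

### 6.1 A subharmonic function

Suppose that along a sequence of CFTs

$$\Delta_0\ge\frac c{12}(1+x_g^2),\qquad\tfrac12\le x_g\le\tfrac34 .$$

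We will bound $x_g$. No twist gap is assumed until Section 6.4. Set $N=\pi c/3$ and $\mathcal C(\tau)=1/(2\,{\rm Im}\,\tau)$, so that the Cardy growth is $e^{N\mathcal C}$. Define

$$Z_H=Z-\chi,\qquad \mathcal Z(\tau)=Z_H(\tau)-\chi(-1/\tau),\qquad W=\max\Big(1,\ \sup_{y>0}Z_H(iy)e^{-N\mathcal C(iy)}\Big).$$

The function $\mathcal Z$ is $S$-invariant. Since $|Z_H(\tau)|\le Z_H(i\,{\rm Im}\,\tau)$ and ${\rm Im}(-1/\tau)\le1/{\rm Im}\,\tau$, the subharmonic functions

$$U_c=N^{-1}\log(|\mathcal Z|/W)$$

satisfy $U_c\le\mathcal C+o(1)$ locally uniformly.

This bound is attained somewhere. For $y\le1$, equation (2.1) gives $Z_H(iy)\le e^{N\mathcal C(iy)+o(c)}$. For $y\ge1/x_g$, the gap gives

$$Z_H(iy)\le Z_H(i/x_g)\,e^{-N(y-1/x_g)x_g^2/2},$$

and $-x_g^2/2$ is the slope of the strictly convex function $\mathcal C(iy)$ at $y=1/x_g$. Fix $\eta>0$ and pass to a subsequence on which $N^{-1}\log W$ converges.

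- If the limit is positive, the supremum defining $W$ is attained in $[1,1/x_g]$. At that point $Z_H$ dominates $\chi(i/y)$.
- If the limit is zero, then at $y=1/x_g+\eta$ the term $\chi(i/y)$ dominates $Z_H$.

In both cases $U_c=\mathcal C+o(1)$ at some point $iy_c$. We may assume $y_c\to y_*\in[1,1/x_g+\eta]$.

Let $U$ be the upper semicontinuous regularization of $\limsup U_c$. It is subharmonic, and Hartogs' lemma gives $U(iy_*)\ge\limsup U_c(iy_c)$ [17]. Thus

$$U\le\mathcal C,\qquad U(-1/\tau)=U(\tau),\qquad U(iy_*)=\mathcal C(iy_*). \tag{6.1}$$

### 6.2 A harmonic majorant

As in [2, 10], we work on a strip whose two boundaries are exchanged by $S$. For $0\le{\rm Re}\,p\le\pi$, put $m=\cos p$ and

$$\varphi(m)=\frac{\arcsin\sqrt m}{\sqrt m}=\int_0^1\frac{dt}{\sqrt{1-mt^2}},\qquad \tau(p)=i\,\frac{\varphi(m)}{\varphi(-m)},\qquad z^2=\frac4{\pi^2}\,m\,\varphi(-m)^2 .$$

Here $m$ ranges over the plane cut along $(-\infty,-1]$ and $[1,\infty)$, where ${\rm Re}\,\varphi>0$. Define a holomorphic function $A(p)$ by

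$$dA=\tfrac i2z^2\,d\tau,\qquad A(0)=x_0/2 .$$

We need five properties of these functions.

**Symmetry.** Under $p\to\pi-p$ we have $m\to-m$, $\tau\to-1/\tau$ and $z^2\to\tau^2z^2$. Hence $dA$ is invariant. Since $p=\pi/2$ is a fixed point, $A(\pi-p)=A(p)$.

**The boundary.** On ${\rm Re}\,p=0$ write $m=\sinh^2(\pi x/2)$, with $x\ge x_0$. Then $z^2=x^2$ and

$$\tau=\frac{\pm k+i}{x},\qquad\cosh\frac{\pi k}2=\sinh\frac{\pi x}2 . \tag{6.2}$$

Along this curve $d\,{\rm Re}A=-\frac12x^2\,d(1/x)=dx/2$. Therefore ${\rm Re}A=x/2=\mathcal C(\tau)$.

**Infinity.** As $|{\rm Im}\,p|\to\infty$, we have $\tau\to\pm1$ with ${\rm Im}\,\tau\sim\pi/|p|$, and $A=O(|p|)$. Since ${\rm Im}\,\tau>0$ on both boundaries, the maximum principle shows that $\tau$ stays in the upper half-plane.

**The real segment.** As $p$ decreases from $\pi/2$ to $0$, the point $\tau=iy$ moves from $i$ to $i/x_0$. Here $yz=\frac2\pi\arcsin\sqrt m<1$, so

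$$\frac d{dy}(\mathcal C-A)=\frac12\Big(z^2-\frac1{y^2}\Big)<0 .$$

The difference vanishes at the endpoint. Hence $A<\mathcal C$ for $1\le y<1/x_0$.

**The point $p=0$.** Because $\sqrt{1-m}=\sqrt2\sin(p/2)$, both $\tau$ and $A$ continue analytically through $p=0$, with $\tau'(0)\ne0$. At that point $dA/d\tau=ix_0^2/2$, so ${\rm Re}A$ and $\mathcal C$ have the same gradient. Thus

$$|\mathcal C(\tau(p))-{\rm Re}A(p)|\le K|p|^2\qquad\text{near }p=0. \tag{6.3}$$

### 6.3 The torus bound

The function

$$V(p)=U(\tau(p))-{\rm Re}A(p)$$

is subharmonic in the strip and bounded above by $O(1+|p|)$. By (6.1) and (6.2) it is non-positive on ${\rm Re}\,p=0$, and by symmetry also on ${\rm Re}\,p=\pi$. The Phragmén–Lindelöf principle gives $V\le0$.

Consequently $U(iy)<\mathcal C(iy)$ for $1\le y<1/x_0$. Then (6.1) forces $y_*\ge1/x_0$. Letting $\eta\to0$ gives $x_g\le x_0$, which proves (1.2).

### 6.4 Improved bound with a twist gap

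The curve (6.2) approaches the line ${\rm Re}\,\tau=1$ exponentially fast, since $x-k=O(e^{-\pi x})$. This lets us feed in the Proposition.

Take $\gamma=5\pi/3$ and $X=\max(12,C_\gamma/\epsilon)$. On the line ${\rm Re}\,\tau=1$, for ${\rm Im}\,\tau\le1/X$, equation (3.1) gives $U_c\le\mathcal C-5+o(1)$. The two vacuum characters in $\mathcal Z$ are negligible there.

In the variable $\zeta=-1/(\tau-1)$ this line is ${\rm Re}\,\zeta=0$, and

$$\mathcal C=\frac{{\rm Im}\,\zeta}2+\frac{({\rm Re}\,\zeta)^2}{2\,{\rm Im}\,\zeta}.$$

Consider a unit disc centred at $i\ell$, with $\ell\ge X+1$. The subharmonic function $U_c-{\rm Im}\,\zeta/2$ is at most $1/10$ in the disc, and at most $-5+o(1)$ on its vertical diameter. In either half-disc, the diameter has harmonic measure greater than $1/3$ from every point within distance $1/2$ of the centre. It follows that

$$U\le\mathcal C-1\qquad\text{for }|{\rm Re}\,\zeta|<\tfrac12,\quad{\rm Im}\,\zeta>X+1 .$$

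On the branch of (6.2) with the plus sign, $\zeta=x/(x-k-i)$. This lies in the region above for all $x\ge X+2$. Hence $V\le-1$ on one of the two half-lines $p=\pm it$, $t\ge\pi(X+2)$.

The Poisson kernel of the strip for the boundary point $it$ is

$$\frac{\sin({\rm Re}\,p)}{2\pi\,[\cosh(t-{\rm Im}\,p)-\cos({\rm Re}\,p)]}.$$

Integrating it over that half-line gives

$$V(p)\le-\vartheta\,{\rm Re}\,p\qquad\text{for }|p|\le1,\ {\rm Re}\,p>0,\qquad\vartheta=\kappa e^{-\pi X}. \tag{6.4}$$

It remains to show that (6.4) pushes $y_*$ away from $1/x_0$. If $y_*-1/x_0$ exceeds a small absolute constant, there is nothing to do. Otherwise $iy_*=\tau(p_*)$ with $p_*\le0$ and $|p_*|\asymp y_*-1/x_0$.

The function $V$ is subharmonic in a full neighbourhood of $p=0$. By (6.1) and (6.3), it satisfies $V(p)\le K|p|^2$ there, and $V(p_*)\ge-K|p_*|^2$.

Take a small circle about $p_*$ of radius $s\ge2|p_*|$. On more than a fifth of this circle ${\rm Re}\,p\ge s/4$. The mean value inequality and (6.4) give

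$$-Ks^2\le V(p_*)\le Ks^2-\vartheta s/20 .$$

So every such radius satisfies $s\ge\kappa\vartheta$, and therefore $|p_*|\ge\kappa\vartheta$. We conclude that $1/x_g+\eta\ge1/x_0+\kappa\vartheta$ for every $\eta>0$. Thus

$$x_g\le x_0-\kappa e^{-\pi X}.$$

Since $X\le K/\epsilon$, this proves (1.3).

## 7 Discussion

We have shown that the lightest black hole of pure gravity lies below $c/9.1266$ by an amount proportional to $c$. The improvement uses OPE data, through a single application of reflection positivity at genus two. Along the way, (1.2) rules out the extrapolated slope $1/9.08$. We have not addressed whether $\mu_0$ is the best slope obtainable from the torus alone.

The twist gap cannot simply be dropped from the Proposition, because a theory with an integer spectrum has $|Z(1+iy)|=Z(iy)$. It may still be unnecessary for a strict improvement of (1.2). The curve (6.2) calls for a revival slightly *before* the light-crossing time, and currents might forbid this for a different reason. We have not been able to prove that.

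No CFT with $c>1$ is rigorously known to have a twist gap [18], so (1.3) should be read as a constraint on where such theories can lie. It would be valuable to make $C$ explicit. This would require replacing our crude estimates with the actual semiclassical genus-two blocks.

## A Details of the bound on correlators

Here we prove the Lemma of Section 2.2. Only $\Delta_0>c/11$ is used.

### A.1 Local coordinates

Let $b_n(h)$ be the squared norm of $L_n$, $n\ge1$, on states of weight $h$. The Virasoro commutator gives

$$b_n(h)\le b_n(h-n)+2nh+cn^3/12 .$$

Iterating, $\|L_n\|\le2n(c+\Delta)$ on states of dimension at most $\Delta$.

A change of local coordinate $g$ with $g'(0)=1$ is joined to the identity by the path $g(sz)/s$, $0\le s\le1$. After a fixed rescaling of $z$, this path is generated by $\sum_{n\ge1}a_n(s)L_n$ with $|a_n|\le K2^{-n}$. So the change of coordinate and its inverse have norm at most $e^{K(c+\Delta)}$, uniformly over a compact family of maps. It suffices to prove the Lemma for one choice of coordinates.

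### A.2 Vacuum descendants

First suppose that all four vectors are vacuum descendants of level at most $c/11$. Identify the vacuum modules at different central charges using the basis of monomials in $L_{-n},\bar L_{-n}$ with $n\ge2$. We use three facts.

1. The correlator of four fixed vectors is a polynomial in the central charge, of degree at most $n=\lfloor4c/11\rfloor$.

2. Norms satisfy $\|v\|_{c'}\le\|v\|_c$ for $1\le c'\le c-1$. Indeed, under the diagonal embedding into the product of vacuum modules at $c'$ and $c-c'$, one orthogonal component of $v$ is $v\otimes|0\rangle$.

3. At integer $c'\le c$, the vacuum module embeds in $c'$ copies of a fixed compact boson. For one boson, a sphere with four small holes defines a vector of finite norm. Taking tensor powers bounds the correlator by $e^{Kc}\prod\|v_i\|_{c'}$.

Now extrapolate from the $n+1$ integers $\lfloor c\rfloor-1-j$, $0\le j\le n$. Newton's formula increases the bound by at most $\sum_{j\le n}(j+1)2^j\le5^n$. Hence the correlator at central charge $c$ is at most $e^{Kc}$.

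### A.3 General states

Take two copies of a flat torus of circumference 1 and length $\ell$. Glue them crosswise along a slit covering half the circumference. The amplitude is a two-point function of the $\mathbb Z_2$ twist field $\sigma$, which has dimension $c/8$ [19]. With $E=\Delta-c/12$, it equals

$$D(\ell)=\sum_{i,j}e^{-2\pi\ell(E_i+E_j)}\,t_{ij},\qquad t_{ij}=\langle ij|\sigma\sigma|ij\rangle .$$

On the covering sphere, any matrix element of $\sigma\sigma$ is $e^{O(c)}$ times a four-point function at the fourth roots of unity. The slit and its complement lift to two reflection axes, each separating the four points into pairs.

One reflection writes $t_{ij}$ as a squared norm, so $t_{ij}\ge0$. It also bounds every matrix element of $\sigma\sigma$ by the geometric mean of two of the $t$'s. The other reflection writes $t_{ij}$ as a Gram matrix. It therefore suffices to prove $D(1)\le e^{Kc}$, since then $t_{ij}\le\mathcal K$.

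Quantize the square torus along its diagonal, of length $\sqrt2$. The two twist fields divide it into a twisted and an untwisted band, each of height $1/(2\sqrt2)$. In this channel $D(1)$ is a sum of terms $|\langle m|\sigma|n\rangle|^2$, multiplied by Boltzmann factors and by phases from translations.

Dropping the phases gives the surface with $\ell=2$, scaled by $1/\sqrt2$. Accounting for the dimension of the two twist fields,

$$D(1)\le2^{c/8}D(2).$$

Split the states into those with $\Delta\le c/11$ and the rest. The former are vacuum descendants, so by Section A.2 they contribute at most $e^{Kc}$. The latter have $E\ge c/132$. The triangle inequality for the Gram matrix and the positivity of $t_{ij}$ give

$$\sqrt{D(1)}\le2^{c/16}\sqrt{D(2)}\le e^{Kc}+2^{c/16}e^{-2\pi c/132}\sqrt{D(1)} .$$

Since $(\log2)/16<0.044$ and $2\pi/132>0.047$, the last term can be absorbed on the left. Hence $D(1)\le e^{Kc}$, which proves the Lemma.
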